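\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Spectral properties of harmonic tori in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Extremal metrics for Laplace eigenvalues on the torus come from harmonic maps to spheres. The number of the extremal eigenvalue has been found for special families, such as bipolar surfaces to Otsuki tori. We express it through the spectral curve for every non-isotropic harmonic torus. We deduce that $\lambda_k\mathrm{Area}\leqslant 8\pi(k+1)$ for every metric on the torus, and that for even $k$ the supremum in each conformal class exceeds the preceding one by exactly $8\pi$.
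\end{abstract}

\section*{Introduction.}
Let $(M,g)$ be a closed Riemannian surface. We list the eigenvalues of its Laplace--Beltrami operator $\Delta$ with multiplicities, $0=\lambda_0<\lambda_1\leqslant\lambda_2\leqslant\ldots$, and put
$$
\Lambda_k(M,g)=\lambda_k(M,g)\mathrm{Area}(M,g),\qquad \Lambda_k(M,[g])=\sup_{\tilde g\in[g]}\Lambda_k(M,\tilde g),
$$
where $[g]$ is the conformal class. These suprema are finite by a theorem of Korevaar~\cite{Kor}. Colbois and El Soufi~\cite{CE} showed that
\begin{equation}\label{bubble}
\Lambda_k(M,[g])\geqslant\Lambda_{k-1}(M,[g])+8\pi,\qquad k\geqslant1.
\end{equation}
On the sphere equality holds.
\begin{theorem}[Karpukhin, Nadirashvili, Penskoi, Polterovich~\cite{KNPP1}]\label{sphere}
Every metric on $\Sp^2$ satisfies $\Lambda_k(\Sp^2,g)\leqslant8\pi k$.
\end{theorem}

For the torus, Kao, Lai and Osting~\cite{KLO} conjectured that
\begin{equation}\label{KLO}
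\sup_g\Lambda_k(\T,g)=\frac{8\pi^2}{\sqrt3}+8\pi(k-1).
\end{equation}
The case $k=1$ is due to Nadirashvili~\cite{Nad}, and the case $k=2$ was recently proved by Pigazzini~\cite{Pig}. For general $k$ the best bound known to us is that of Kang~\cite{Kang}: in the conformal class with reduced modulus $a+ib$ one has $\Lambda_k\leqslant8\pi k+\frac{2\pi^2}{b}\lceil k/2\rceil$. Its excess over~(\ref{KLO}) grows linearly in $k$.

These problems are governed by harmonic maps $\Phi\colon M\to\Sp^n$. Put $\cE(\Phi)=\int_M|d\Phi|^2$, and let the \emph{index} $\ind\Phi$ be the number of negative eigenvalues of $\Delta-|d\Phi|^2$. If $\Phi$ is a minimal immersion, then $\ind\Phi$ is the number $N(2)$ of Laplace eigenvalues below $2$. The induced metric is then extremal for $\Lambda_{N(2)}$, with value $\cE(\Phi)$, see~\cite{EI}. In the opposite direction the following is known.
\begin{theorem}[\cite{EI,Pet2,KNPP2}]\label{exist}
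Suppose that $\Lambda_k(M,[g])$ is attained by a smooth metric, or that~(\ref{bubble}) is strict. Then there is a non-constant harmonic map $\Phi\colon(M,g)\to\Sp^n$ with $\ind\Phi\leqslant k$ and $\cE(\Phi)=\Lambda_k(M,[g])$.
\end{theorem}

Karpukhin~\cite{Kar} proved that the bipolar surface $\tilde O_{p/q}$ to an Otsuki torus has index $2q+4p-2$ for odd $q$ and $q+2p-2$ for even $q$. Other families were treated by Lapointe~\cite{Lap}, Penskoi~\cite{Pen1,Pen2}, Morozov~\cite{Mor} and Li~\cite{Li}. All these computations use a circle action to separate variables. For Gauss maps of Wente tori, which have no such action, estimates were given by Rossman~\cite{Ros}.

Here we assume no symmetry. Call $\Phi\colon\C/\Gamma\to\Sp^n$ \emph{isotropic} if $\partial_z^j\Phi\cdot\partial_z^j\Phi\equiv0$ for all $j\geqslant1$. A non-isotropic map has a \emph{spectral curve}, a bordered Riemann surface $S$ with a holomorphic map $\kappa$ to the dual torus. The points of $S$ label Bloch solutions of $\Delta f=|d\Phi|^2f$. Let $\nu$ be the number of interior zeros of $\kappa$, with multiplicity. A second number $\delta$ counts only those zeros at which the Bloch multiplier is trivial. Precise definitions are given in Section~\ref{defs}.

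\begin{theorem}\label{main1}
Every non-isotropic harmonic map $\Phi\colon\T\to\Sp^n$ satisfies
$$
\ind\Phi=\nu-n_{\geqslant0}(I).
$$
Here $I$ is the Hermitian form of Section~\ref{defs}, which acts on a space of dimension at most $\delta$, and $n_{\geqslant0}$ counts non-negative eigenvalues. In particular, $\nu-\delta\leqslant\ind\Phi\leqslant\nu$, and $\ind\Phi=\nu$ if no interior point of $S$ has trivial multiplier.
\end{theorem}

For bipolar surfaces to minimal tori in $\Sp^3$ the form $I$ is an explicit Pick matrix, under a non-degeneracy assumption (Proposition~\ref{pick}). The theorem of~\cite{Kar} is a case where this matrix has size one. For isotropic maps we only estimate the index, which suffices for the next two theorems.

\begin{theorem}\label{main2}
Every non-constant harmonic map $\Phi\colon\T\to\Sp^n$ of index $k$ satisfies $\cE(\Phi)\leqslant16\pi\lceil k/2\rceil$.
\end{theorem}

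\begin{theorem}\label{main3}
For every metric $g$ on the torus and every $k\geqslant1$,
$$
\Lambda_k(\T,g)\leqslant8\pi(k+1).
$$
If $k$ is even, then $\Lambda_k(\T,[g])=\Lambda_{k-1}(\T,[g])+8\pi$, and this supremum is not attained by a smooth metric.
\end{theorem}

The bound exceeds the conjectured value~(\ref{KLO}) by $16\pi-8\pi^2/\sqrt3<4.7$, for every $k$. The second statement reduces the conjecture to odd $k$. Combined with~\cite{Nad}, it gives another proof of the case $k=2$. Even for $k=2$ it extends to all conformal classes an identity obtained in~\cite{Kang} for $a^2+b^2=1$. We do not prove~(\ref{KLO}) for any $k\geqslant3$.

When $|d\Phi|$ is constant, $S$ is a disc, $\nu$ is the number of lattice points in it, and Theorem~\ref{main2} is van der Corput's extension of Minkowski's theorem, applied to that disc. Spectral curves of harmonic tori go back to Hitchin~\cite{Hit} and Burstall~\cite{Bur}. Their relation to the operator $\Delta-|d\Phi|^2$ was studied by Krichever and Nekrasov~\cite{KN}. Section~\ref{even} adapts the inverse construction of Veselov and Novikov~\cite{VN} to the Hardy space setting of Segal and Wilson~\cite{SW}. Holomorphic methods for the index of isotropic maps originate in~\cite{MR,Ej}.

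Section~\ref{curve} constructs the spectral curve. Section~\ref{index} proves Theorem~\ref{main1} and applies it to bipolar surfaces. Section~\ref{value} proves Theorems~\ref{main2} and~\ref{main3}.

\section{The spectral curve.}\label{curve}
\subsection{A family of flat connections.}
From now on $M=\C/\Gamma$ carries the metric $|dz|^2$, and $\Phi$ is a non-constant harmonic map. Until Section~\ref{iso} it is non-isotropic. Write $\partial=\partial_z$, $B=\bar\partial\Phi$ and $V=|d\Phi|^2=4|B|^2$. A dot denotes the complex bilinear product. Then $\partial\bar\partial\Phi=-|B|^2\Phi$, and $\ind\Phi$ is the negative index of the form
$$
Q(f)=\int_M|\partial f|^2-|B|^2|f|^2 .
$$

Let $T=\Phi^\perp\subset M\times\C^{n+1}$, and let $\nabla,\bar\nabla$ be the projections of $\partial,\bar\partial$ to $T$. On sections $(f,\eta)$ of $E=\C\oplus T$ define
\begin{equation}\label{conn}
\begin{split}
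\bar D_w(f,\eta)&=(\bar\partial f-B\cdot\eta,\ \bar\nabla\eta+wfB),\\
D_w(f,\eta)&=(\partial f-w^{-1}\bar B\cdot\eta,\ \nabla\eta+f\bar B).
\end{split}
\end{equation}
For $w=1$ this is the trivial connection, acting on $f\Phi+\eta$. Since $\nabla B=0$, the commutator $[D_w,\bar D_w]$ does not depend on $w$. So all these connections are flat, and
\begin{equation}\label{curv}
[\nabla,\bar\nabla]\eta=(B\cdot\eta)\bar B-(\bar B\cdot\eta)B.
\end{equation}
They preserve the bilinear form $wf_1f_2+\eta_1\cdot\eta_2$. For $|w|=1$ they are unitary, that is, $D_w^*=-\bar D_w$. The first component of a parallel section solves $\Delta f=Vf$.

Let $\Gamma^*=\{\xi\in\C:\mathrm{Re}(\bar\xi\gamma)\in2\pi\mathbb Z\text{ for }\gamma\in\Gamma\}$. Every character $\Gamma\to\C^*$ is the restriction of a function
$$
e(z)=\exp\tfrac i2(\kappa'z+\kappa\bar z).
$$
The pair $(\kappa,\kappa')$ is unique up to adding $(\xi,\bar\xi)$ with $\xi\in\Gamma^*$, and the character is unitary iff $\kappa'=\bar\kappa$. If a parallel section has multiplier $e|_\Gamma$, then dividing it by $e$ gives a joint eigensection of $(\bar D_w,D_w)$ on $M$ with eigenvalues $-\frac i2(\kappa,\kappa')$. Triangularizing the holonomy shows that for $w\ne0$ the whole spectrum arises in this way, with the same algebraic multiplicities.

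\begin{prop}\label{discrete}
The spectrum of $\bar D_0$ is discrete.
\end{prop}
\begin{proof}
The operator is triangular, so it suffices to treat $\bar\nabla$. Put $\Phi_j=\partial^j\Phi$ and take the least $r\geqslant1$ with $c=\Phi_r\cdot\Phi_r\not\equiv0$. Differentiating $\Phi\cdot\Phi=1$ gives $\Phi_i\cdot\Phi_j=0$ for $0<i+j<2r$, and $\Phi_i\cdot\Phi_j=\pm c$ for $i+j=2r$. Each $\bar\partial\Phi_j$ with $j\geqslant1$ is a combination of $\Phi_0,\ldots,\Phi_{j-1}$. Hence $c$ is holomorphic, and so constant.

It follows that $\Phi_1,\ldots,\Phi_{2r-1}$ frame a subbundle $F\subset T$ on which the bilinear product is non-degenerate. In this frame $\bar\nabla$ is triangular with $\bar\partial$ on the diagonal. The projection $\pi$ onto the bilinear complement $F^\perp$ commutes with $\bar\nabla$. By~(\ref{curv}), $[\nabla,\bar\nabla]$ maps $F^\perp$ into $F$. So $(\pi\nabla,\bar\nabla)$ is a flat connection on $F^\perp$, and $\bar\nabla$ has discrete spectrum there too.
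\end{proof}

Thus $\bar D_w$ has compact resolvent for every $w\in\C$, and its Riesz projections depend holomorphically on $w$.

\subsection{Construction of the curve.}
Below, holomorphic on a compact set means holomorphic in a neighbourhood of it. A bracket $\langle V\rangle$ denotes the mean over $M$.

\begin{prop}\label{spec}
There is a compact connected bordered Riemann surface $\bar S$, with interior $S$, a branched covering $w\colon\bar S\to\{|w|\leqslant1\}$, and a pair $(\kappa,\kappa')$ on $\bar S$ defined modulo the pairs $(\xi,\bar\xi)$, with the following properties.
\begin{itemize}
\item[(i)] For generic $w$ the holonomy of~(\ref{conn}) is diagonalizable. Its non-trivial characters are simple, and they are the multipliers $e|_\Gamma$ of the points of $\bar S$ over $w$.
\item[(ii)] The function $\kappa$ is holomorphic. So is $\kappa'$, except for one simple pole $P_0$, which lies over $w=0$. For a suitable branch, $\kappa(P_0)=0$ and $(\kappa\kappa')(P_0)=\langle V\rangle$.
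\item[(iii)] On $\partial S$ one has $\kappa'=\bar\kappa$.
\item[(iv)] There is a holomorphic involution $\sigma$ of $\bar S$ that preserves $w$ and changes the sign of $(\kappa,\kappa')$. It fixes $P_0$ and no point of $\partial S$.
\end{itemize}
\end{prop}
\begin{proof}
The pairs $(w,\kappa)$ such that $-\frac i2\kappa$ is an eigenvalue of $\bar D_w$ form an analytic curve in $\C\times\C/\Gamma^*$, which is finite over $\C$. For $|w|=1$ the holonomy is diagonalizable and distinct characters have distinct $\kappa$. By analyticity both facts hold for generic $w$. So $\kappa'$ is defined on the normalization of the curve and is holomorphic where $w\neq0$. Eigenvalues of an analytic family of unitary matrices are analytic in the parameter, so the normalization is unbranched over $|w|=1$. Let $\bar S$ be the union of the components of its part over the closed disc whose multiplier is not identically trivial. Then (iii) holds.

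Take an eigenvalue $-\frac i2\kappa_0$ of $\bar D_0$ and the corresponding Riesz projection $\Pi_w$, for small $w$. It commutes with $D_w$. On its range $D_w$ is a matrix function with at most a simple pole at $w=0$. By~(\ref{conn}) the image of the residue consists of sections $(f,0)$ in the range of $\Pi_0$. Such an $f$ is a generalized eigenfunction of $\bar\partial$. So the residue has rank at most one, and it vanishes unless $\kappa_0\in\Gamma^*$. The characteristic polynomial of this matrix therefore has at most a simple pole. Hence $\kappa'$ has at most one pole $P_0$. If it exists, it is simple, $\kappa(P_0)\in\Gamma^*$, and the character on its component is simple.

On a component without a pole, $\kappa'-\bar\kappa$ is a single-valued harmonic function vanishing on the boundary. Then $\kappa$ and $\kappa'$ are constant, and the multiplier is trivial, as one sees at $w=1$. So $\bar S$ is either empty or connected and containing $P_0$. If it were empty, the range of $\Pi_w$ for $\kappa_0=0$ would consist of parallel sections. It has a holomorphic section $X(w)$ with $X(0)=(1,0)$. The second component of $D_wX$ at $w=0$ is $\bar B\not\equiv0$, a contradiction.

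Near $P_0$ take the branch with $\kappa(P_0)=0$ and a holomorphic nowhere vanishing family of joint eigensections $(\phi,\eta)$. Here $\phi\not\equiv0$, since otherwise $\nabla\eta=-\frac i2\kappa'\eta$ would make $\kappa'$ bounded. Dividing $\phi$ by a power of a local coordinate, we get a family with $\phi(\cdot,P_0)\not\equiv0$ and
\begin{equation}\label{bloch}
(\partial+\tfrac i2\kappa')(\bar\partial+\tfrac i2\kappa)\phi+\tfrac14V\phi=0.
\end{equation}
Dividing~(\ref{bloch}) by $\kappa'$ shows that $\phi(\cdot,P_0)$ is constant. Integrating~(\ref{bloch}) over $M$ then gives $(\kappa\kappa')(P_0)=\langle V\rangle$.

The holonomy is orthogonal, so its set of characters is closed under inversion. This defines $\sigma$. Its fixed points are branch points of $w$, and so are interior.
\end{proof}

\subsection{The numbers $\nu,\delta$ and the form $I$.}\label{defs}
Let $P\in S$ be a zero of $\kappa\colon S\to\C/\Gamma^*$. For the branch with $\kappa(P)=0$ put $a_P=\ord_P\kappa$ and $b_P=\ord_P\kappa'$. Thus $a_{P_0}=1$, $b_{P_0}=-1$, and $b_P>0$ iff the multiplier at $P$ is trivial. Summing over these zeros, define
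$$
\nu=\sum_Pa_P,\qquad\delta=\sum_{P\ne P_0}\min(a_P,b_P),\qquad m=1+\frac12\sum_{P\ne P_0}(a_P-b_P)_+ .
$$
Then $\nu-\delta=2m-1$. The number $m$ is an integer, because $\sigma$ permutes the zeros and both orders are odd at a fixed one.

Let $\cO$ be the space of holomorphic maps from the closed disc to $C^\infty(M,E)$. Let $H$ be its closure in $L^2(\{|w|=1\}\times M)$, where the circle has total mass one. Put
$$
H^+=H\oplus\{w^{-1}(f,0):f\in L^2(M)\}.
$$
The families~(\ref{conn}) define maps $\bar D\colon\cO\to H$ and $D\colon\cO\to H^+$ with $\|\bar DX\|=\|DX\|$. Let $H_0\subset H$ be their common kernel. If $X=w^{-1}(f,0)+O(1)$ and $DX=0$, then $f\bar B=0$ and so $f=0$. Hence $H_0$ is also their kernel in $H^+$.

On $\mathcal F=(H\ominus H_0)\oplus(H^+\ominus H_0)$ consider the Hermitian form
$$
I(Z,Y)=\|Z\|^2-\|Y\|^2.
$$
Call a pair \emph{closed} if $DZ=\bar DY$ in the sense of distributions. Call it \emph{exact} if it is a limit of pairs $(\bar DX,DX)$ with $X\in\cO$. Exact pairs are closed and are $I$-orthogonal to all closed pairs. The form in Theorem~\ref{main1} is the one induced by $I$ on the quotient $K$ of the closed pairs by the exact ones.

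\section{Computation of the index.}\label{index}
\subsection{A local count.}
Fix $w_0$ with $|w_0|\leqslant1$. For $w$ near $w_0$ let $\Pi_w$ be the Riesz projection of $\bar D_w$ for a small circle around $0$. Let $\cM$ be the module of holomorphic germs $X(w)$ at $w_0$ with $\Pi X=X$, and put $\cN=\cM/\ker\bar D$. This is a free module of finite rank over the convergent power series in $w-w_0$. By Proposition~\ref{spec}(i), the eigenvalues of $(\bar D,D)$ on $\cN$ are the branches of $-\frac i2(\kappa,\kappa')$ near the zeros of $\kappa$ over $w_0$. Therefore, for $|w_0|<1$,
$$
\dim\cN/\bar D\cN=\ord_{w_0}\det\bar D=\sum_{w(P)=w_0}a_P.
$$

We shall use two further facts. First, the kernels of $\bar D$ on the modules $\cM$ form a holomorphic vector bundle over a disc. So local holomorphic solutions of an equation $\bar DX=Z$ can be corrected to a global one. Second, the projection $p_0(w)$ onto the generic kernel of $\bar D_w$ along its image is meromorphic in $w$. It is orthogonal for $|w|=1$, so it has no poles there.

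\begin{prop}\label{count}
The space $\cV=H\ominus(H_0+\overline{\bar D\cO})$ has dimension $\nu$, and $\dim K\leqslant\delta$.
\end{prop}
\begin{proof}
Taking the germs of $\Pi Z$ defines a continuous map
$$
R\colon H\to\bigoplus_{|w_0|<1}\cN/\bar D\cN
$$
to a space of dimension $\nu$. It is onto by interpolation, and it vanishes on $H_0$ and on $\bar D\cO$. Conversely, let $Z\in\cO$ and $RZ=0$. Then $p_0Z\in H_0$, and $\bar DX=Z-p_0Z$ is locally solvable in the open disc. After multiplying $Z$ by a polynomial $\rho$ with zeros on the unit circle, it is solvable near the circle as well. So $\rho Z\in H_0+\bar D\cO$, and the same holds for $\rho(w)Z/\rho(tw)$ with $0<t<1$. These functions converge to $Z$ as $t\to1$. Since $\cO\cap\ker R$ is dense in $\ker R$, we obtain $\dim\cV=\nu$.

The map $(Z,Y)\mapsto RZ$ is injective on $K$. Indeed, if $RZ=0$ we may subtract an exact pair to make $Z=0$. Then $Y\in H_0$, and so $Y=0$.

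Let $(Z,Y)$ be closed. Near $w_0$ write $\Pi Z=\bar DX$, where $X$ is a meromorphic section of $\cN$. Then $\Pi Y=DX$, and the $w_0$-component of $RZ$ is determined by $X$ modulo $\cN$. Let $\cN^+$ be the image of the germs allowed in $H^+$. It equals $\cN$ if $w_0\neq0$. If $w_0=0$, then $\dim\cN^+/\cN\leqslant1$, because $\Pi_0(f,0)=(\langle f\rangle,0)$. For every $t\in\C$ we have $(\bar D+tD)X\in\cN^+$. So the possible $X$ modulo $\cN$ span a space of dimension at most
$$
\ord_{w_0}\det(\bar D+tD)+\dim\cN^+/\cN .
$$
For generic $t$ the first term is $\sum_{w(P)=w_0}\min(a_P,b_P)$. The point $P_0$ contributes $-1$ to it, which offsets the second term. Summing over $w_0$ gives $\dim K\leqslant\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}.}
For smooth $f$ put
$$
\iota f=\bigl((0,fB),\ w^{-1}(\partial f,0)\bigr),\qquad\text{so that}\qquad I(\iota f)=-Q(f).
$$
This pair is the orthogonal projection to $H\oplus H^+$ of $(\bar DX,DX)$ for $X=w^{-1}(f,0)$. For such $X$, and for $X\in\cO$, the $I$-product of the projected pair with $(Z,Y)\in H\oplus H^+$ is $\langle\bar DY-DZ,X\rangle$. The only possible negative power of $w$ in $\bar DY-DZ$ is a term $w^{-1}(h,0)$. Hence a pair is closed iff it is $I$-orthogonal to all exact pairs and to all $\iota f$. In particular, $\iota f$ lies in $\mathcal F$ and is $I$-orthogonal to the exact pairs.

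The exact pairs form the graph of an isometry $\overline{\bar D\cO}\to\overline{D\cO}$. Their $I$-orthogonal complement in $\mathcal F$, taken modulo the exact pairs, is therefore
$$
\mathcal P=\cV\oplus\cV^+,\qquad\cV^+=H^+\ominus(H_0+\overline{D\cO}).
$$
The form $I$ is $\|\cdot\|^2$ on $\cV$ and $-\|\cdot\|^2$ on $\cV^+$, so its positive index on $\mathcal P$ is $\nu$. The classes of the pairs $\iota f$ form a subspace $G\subset\mathcal P$ of positive index $\ind\Phi$. Its $I$-orthogonal complement is $K$, so $\overline G=K^\perp$.

Write the finite-dimensional space $K$ as the sum of a non-degenerate subspace and the radical $K_0$. Passing to the complement of the first summand lowers the positive index by that of $K$. Passing further to the complement of $K_0$ lowers it by $\dim K_0$. Hence $\ind\Phi=\nu-n_{\geqslant0}(I|_K)$. \qed

\subsection{Bipolar surfaces to minimal tori.}
Consider a minimal torus in $\Sp^3$ with second fundamental form $A$. Its bipolar surface lies in $\Lambda^2\mathbb R^4$. The normalized self-dual part of the bipolar map is a harmonic map $\Phi\colon M\to\Sp^2$ with $|d\Phi|^2=2+|A|^2$. It has degree zero and hence is non-isotropic. So $\ind\Phi$ is both the number $N(2)$ of the bipolar immersion and the Morse index of the original torus, cf.~\cite{MP}. Gauss maps of constant mean curvature tori in $\mathbb R^3$ also belong to the case $n=2$.

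\begin{prop}\label{pick}
Let $n=2$. Suppose that every point of $S$ with trivial multiplier is fixed by $\sigma$, and that $d\kappa$ and $d\kappa'$ do not both vanish there. Denote these points by $P_1,\ldots,P_l$. Let $w_j=w(P_j)$, and let $\alpha_j,\beta_j$ be the derivatives of $\kappa,\kappa'$ at $P_j$ in a local coordinate. Then $I$ has the matrix
$$
\left(\frac{\alpha_i\bar\alpha_j-\beta_i\bar\beta_j}{1-w_i\bar w_j}\right)_{i,j=1}^l .
$$
\end{prop}
\begin{proof}
The degree of $w$ is even and at most $3$, so it is $2$. Hence the $w_j$ are distinct and non-zero, and the kernel bundle of $\bar D$ has rank one. Choose a holomorphic generator $s(w)$ of this bundle. Multiplying by an outer function, we may assume that $\|s(w)\|=1$ for $|w|=1$. Then $H_0=H^2s$, where $H^2$ is the scalar Hardy space.

For $|w|=1$ the equation $D_wZ=\bar D_wY$ implies that the components of $Z$ and $Y$ orthogonal to $\ker\bar D_w$ have equal norms. So closed pairs satisfy
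\begin{equation}\label{zero}
I(Z,Y)=\|p_0Z\|^2-\|p_0Y\|^2.
\end{equation}
Away from the points $w_j$, the section $X$ in the proof of Proposition~\ref{count} lies in $\cN$. So $p_0Z$ and $p_0Y$ are holomorphic there.

At $P_j$ one of $\kappa,\kappa'$ is a local coordinate $\zeta$. Hence $\cN$ is free of rank one over the local ring of $S$, say with generator $u$, and $X\in\zeta^{-1}\cN$. Modulo $\zeta\cN$ we get $Z\equiv c_j\alpha_ju$ and $Y\equiv c_j\beta_ju$ for some $c_j\in\C$.

The principal part of $p_0$ at $w_j$ is a well-defined map on $\cN$. It vanishes on $\bar D\cN+D\cN=\zeta\cN$, so the pole is at most simple. It does not vanish on $u$. Otherwise $\cM$ would split off a summand of rank two with a non-degenerate symmetric form for which $\bar D+tD$ is skew. The determinant of $\bar D+tD$ on it would vanish to even order, whereas for generic $t$ this order is one.

Since $Z$ and $Y$ are orthogonal to $H^2s$, after rescaling the $c_j$ we obtain
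$$
p_0Z=s\sum_j\frac{c_j\alpha_j}{w-w_j},\qquad p_0Y=s\sum_j\frac{c_j\beta_j}{w-w_j}.
$$
The vector $(c_j)$ determines the class in $K$, and every vector occurs. To see the latter, choose $Z\in\cO$ with the corresponding value of $RZ$. The equation $\bar DY=DZ$ is then locally solvable in the open disc, with the pole allowed in $H^+$. Near the circle its meromorphic solution with $p_0Y=0$ satisfies $\|Y(w)\|\leqslant\|Z(w)\|$ for $|w|=1$, and so is holomorphic. We correct these solutions to a global one and project $Z,Y$ off $H_0$. Formula~(\ref{zero}) now gives the matrix.
\end{proof}

Let us recover the result of~\cite{Kar}. In the coordinates of that paper, the components of $\Phi=(e^{i(\alpha+\theta)}\cos\varphi,\sin\varphi)$ are linear combinations of the coordinate functions of $\tilde O_{p/q}$. So $\Phi$ is harmonic with $\ind\Phi=N(2)$. It is not onto $\Sp^2$, hence it is non-isotropic. Take $z=x+iy$ with $x=\alpha$. Then $V=V(y)$ is non-constant.

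Put $\kappa=k_1+ik_2$ and $\kappa'=k_1-ik_2$. In a rotating frame the connection matrix of $D_w+\bar D_w$ does not depend on $x$. Its eigenvalues are $0,\pm ik_1$, where
$$
k_1^2=c_0+c_1w^{-1}+\bar c_1w,\qquad c_0\in\mathbb R,\quad c_1=\bar B\cdot\bar B\neq0.
$$
Thus $\lambda=-k_1^2$ maps the disc conformally onto the complement of a segment $J\subset(-\infty,0]$ in the Riemann sphere. The first components of parallel sections are $e^{ik_1x}v(y)$, where $v$ is a Floquet solution of $-v''-Vv=\lambda v$ with quasimomentum $k_2$.

Off $J$ its multiplier is a single-valued function of $k_1$. So the only band edge of this Hill operator outside $J$ can be $0$. The spectrum contains $J$, and by Borg's theorem it has a gap. Hence it equals $J\cup[0,\infty)$, with $0\notin J$. It follows that the only point of $S$ with unitary multiplier is the fixed point $P_1$ over $\lambda=0$. That multiplier is trivial, since $\sin\varphi$ is a periodic solution.

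On the ray $k_1=-i\sqrt\lambda$, $\lambda\geqslant0$, the quasimomentum $k_2$ increases, because $\kappa$ is bounded at $P_0$. So $\tau=dk_2/d\sqrt\lambda$ is positive at $\lambda=0$, and
$$
|\alpha_1|^2-|\beta_1|^2=(\tau-1)^2-(\tau+1)^2<0.
$$
Therefore $N(2)=\nu$. This number is even: $P_0$ and $P_1$ have odd multiplicities, and $\sigma$ pairs the other zeros. Counting zeros of the coordinate functions as in~\cite{Kar} leaves only the values $2q+4p-3$ and $2q+4p-2$ for odd $q$, and $q+2p-3$ and $q+2p-2$ for even $q$. Parity selects the second value in both cases. This replaces the elliptic integral estimate of~\cite{Kar}.

\section{The value of the functional.}\label{value}
The idea is to replace $V$ by an even potential with the same spectral curve. An even potential descends to the sphere $M/\{\pm1\}$, where Theorem~\ref{sphere} applies.

\subsection{An even potential.}\label{even}
Now let $P_0,P_1,\ldots,P_l$ denote all fixed points of $\sigma$. At $P_j$ with $j\geqslant1$ we have $\kappa'=\bar\kappa$, and the multiplier takes values $\pm1$.

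A neighbourhood of $\bar S/\sigma$ is an open Riemann surface, so it carries a $1$-form with any prescribed divisor. By pulling back we obtain a $\sigma$-invariant meromorphic form $\Omega$ on $\bar S$ without zeros, whose poles are simple and are exactly the points $P_j$. Let $r_j$ be its residues, normalized by $r_0=1$. By the Mittag-Leffler theorem there is a $\sigma$-odd function $h$, holomorphic on $\bar S\setminus\{P_0\}$, such that $h-\frac i2\kappa'$ is holomorphic at $P_0$. Here we use the branch with $\kappa(P_0)=0$. By oddness, $h-\frac i2\kappa'$ vanishes at $P_0$, and $h$ vanishes at $P_1,\ldots,P_l$.

On $\cH=L^2(\partial S)\oplus\C^l$ define a norm and a symmetric bilinear form by
$$
\|u\|^2=\frac1{2\pi}\int_{\partial S}|u|^2|\Omega|+\sum_{j\geqslant1}|r_j||u_j|^2,\qquad
[u,v]=\frac1{2\pi i}\int_{\partial S}u\,\sigma^*v\,\Omega-\sum_{j\geqslant1}r_ju_jv_j.
$$
Then $[u,v]=\langle u,Cv\rangle$ for an antiunitary involution $C$. Regard the Hardy space $W=H^2(S)$ as a closed subspace of $\cH$, with $u_j=u(P_j)$. Put $W'=\{u\in W:u(P_0)=0\}$. The residue theorem gives
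\begin{equation}\label{res}
[u,v]=u(P_0)v(P_0),\qquad u,v\in W.
\end{equation}

The annihilator of $W'$ for this form is exactly $W$. Indeed, suppose that $v$ annihilates $W'$, and test it on functions vanishing at all $P_j$. By the F.~and M.~Riesz theorem for bordered surfaces~\cite{Roy}, $\sigma^*v\,\Omega$ extends to $S$ with at most simple poles at these points. So the boundary component of $v$ lies in $H^2(S)$. Testing on the remaining functions gives $v_j=v(P_j)$.

Multiplication by $e^{zh}$ is bounded on $\cH$ and preserves $[\cdot,\cdot]$. Put $W_z=e^{zh}W$ and $W'_z=e^{zh}W'$. Then $W_z^\perp=CW'_z$, and $W_z\ominus W_z'=W_z\cap CW_z$ is a line. Let $\psi(z)=e^{zh}\chi(z)$ be the vector on this line with $\chi(z)(P_0)=1$. It is smooth in $z$. By~(\ref{res}) we have $[\psi,\psi]=1$, which forces $C\psi=\psi$ and $\|\psi\|=1$. We write $\psi(z,P)$ for its value at $P$.

\begin{prop}\label{pot}
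The function $U=4\|\partial\psi\|^2$ is $\Gamma$-periodic and even, and $\int_MU=\int_MV$. Moreover, $\partial\psi\perp W_z$ and $\psi(-z,P)=\psi(z,\sigma P)$. The function $\phi=\psi/e$ is $\Gamma$-periodic in $z$ and holomorphic near $P_0$, with $\phi(z,P_0)=1$.
\end{prop}
\begin{proof}
Since $\bar\partial\chi\in W'$, we have $\bar\partial\psi\in W'_z$. Hence $\partial\psi\in CW'_z=W_z^\perp$. Next,
$$
\partial\bar\partial\psi=e^{zh}(h\bar\partial\chi+\partial\bar\partial\chi)\in W_z.
$$
This vector is fixed by $C$, so it is a multiple of $\psi$. As $\|\psi\|=1$, we get $\Delta\psi=U\psi$.

For $\gamma\in\Gamma$ the multiplier $e(\gamma)$ is a single-valued function on $\bar S\setminus\{P_0\}$, and it acts unitarily on $\cH$. The quotient $e(\gamma)e^{-\gamma h}$ is holomorphic on $\bar S$, has no zeros, and equals $1$ at $P_0$. Hence $e(\gamma)$ maps $W_z$ onto $W_{z+\gamma}$ and preserves the normalization. So $\psi(z+\gamma)=e(\gamma)\psi(z)$. In the same way the unitary operator $\sigma^*$ maps $\psi(z)$ to $\psi(-z)$. Thus $U$ is periodic and even, and $\phi$ has the stated properties.

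Finally, $\phi$ solves~(\ref{bloch}) with $U$ in place of $V$. Integrating as before gives $\langle U\rangle=(\kappa\kappa')(P_0)=\langle V\rangle$.
\end{proof}

\subsection{An estimate for even functions.}
\begin{prop}\label{pos}
The inequality $\int_M|df|^2\geqslant\int_MU|f|^2$ holds on a subspace of codimension at most $m$ in the space of smooth even functions on $M$.
\end{prop}
\begin{proof}
Let $f$ be even. Expand in a Fourier series
$$
Z=\psi\,\bar\partial f=e\sum_{\xi\in\Gamma^*}c_\xi(P)e^{i\mathrm{Re}(\bar\xi z)}
$$
and define
$$
Y=e\sum_{\xi\in\Gamma^*}\frac{\kappa'+\bar\xi}{\kappa+\xi}\,c_\xi(P)e^{i\mathrm{Re}(\bar\xi z)}.
$$
The function $Y$ does not depend on the branch of $(\kappa,\kappa')$. The fractions have modulus one on $\partial S$, so they are holomorphic near $\partial S$, and they are uniformly bounded there. Thus $Y(z,\cdot)$ is of class $H^2$ near the boundary. It is holomorphic in $S$, except possibly at the zeros of $\kappa$. We now impose $m$ linear conditions on $f$ which ensure that
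\begin{equation}\label{incl}
Y-f\,\partial\psi\in W_z\qquad\text{for all }z.
\end{equation}

At a zero $P\ne P_0$ take the branch with $\kappa(P)=0$. Only the term with $\xi=0$ can be singular, and it is regular iff $\ord_Pc_0\geqslant a_P-b_P$. Since $\bar\partial f$ is odd, Proposition~\ref{pot} gives $\sigma^*c_0=-c_0$. So the conditions at $P$ and at $\sigma P$ coincide. If $\sigma P=P$, then $c_0$ is an odd germ, and only $\frac12(a_P-b_P)_+$ conditions remain. Altogether this gives $m-1$ conditions.

At $P_0$ we have $c_\xi(P_0)=\frac i2\xi\hat f(\xi)$, where $\hat f(\xi)$ are the Fourier coefficients of $f$. In particular $c_0(P_0)=0$. Our last condition is $(c_0/\kappa)(P_0)=\frac i2\hat f(0)$. It gives $Y/e=\frac i2\kappa'f+O(1)$ at $P_0$. The function $f\partial\psi/e$ has the same expansion, so~(\ref{incl}) holds.

For almost every $P\in\partial S$, Parseval's identity gives $\int_M|Y|^2=\int_M|Z|^2$. At $P_j$ with $j\geqslant1$ we have $\int_M|Y|^2\leqslant\int_M|Z|^2$. Indeed, all fractions have modulus one there, except for the one with $\xi=0$ when $\kappa(P_j)=0$. In that case $c_0\kappa'/\kappa$ is odd and holomorphic, so it vanishes at $P_j$. Using~(\ref{incl}) and $\partial\psi\perp W_z$, we conclude that
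$$
\frac14\int_MU|f|^2=\int_M\|f\partial\psi\|^2\leqslant\int_M\|Y\|^2\leqslant\int_M\|Z\|^2=\frac14\int_M|df|^2.\qedhere
$$
\end{proof}

\subsection{Isotropic maps.}\label{iso}
We use Clifford's theorem for an integral projective curve, see~\cite{EKS} and~\cite[Lemma~3.1]{KM}. It states that a line bundle $L$ with $h^0(L),h^1(L)\geqslant1$ satisfies $h^0(L)\leqslant\frac12\deg L+1$. If equality holds, then $L$ is trivial or dualizing, or the curve has a morphism of degree two to $\mathbb P^1$.

\begin{prop}\label{isoprop}
Let $\Phi$ be isotropic. Then $\cE(\Phi)=8\pi d$ for an integer $d$, and $\ind\Phi\geqslant d$ if $d\geqslant3$.
\end{prop}
\begin{proof}
We recall the classical description of such maps~\cite{Cal,Bar}. We may assume that $\Phi$ is linearly full in $\Sp^{2r}$. The derivatives $\bar\partial^j\Phi$, $j\geqslant1$, span a holomorphic isotropic subbundle $F_{-1}$ of rank $r$, and
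$$
\C^{2r+1}=F_{-1}\oplus\C\Phi\oplus\overline{F_{-1}}.
$$
Adding $\Phi,\partial\Phi,\ldots,\partial^j\Phi$ to $F_{-1}$ gives holomorphic subbundles $F_j$, $0\leqslant j\leqslant r$. The line bundles $L_j=F_j/F_{j-1}$ are joined by non-zero holomorphic maps $\partial\colon L_{j-1}\to L_j$, $1\leqslant j\leqslant r$, and $L_0$ is trivial. The quotient $G=\C^{2r+1}/F_{-1}$ has degree $\cE(\Phi)/4\pi$. This degree is even, because the tautological determinant on the isotropic Grassmannian is a square. Thus
$$
0=\deg L_0\leqslant\ldots\leqslant\deg L_r,\qquad\sum_j\deg L_j=2d.
$$

By the Riemann--Roch theorem, $h^0(G)\geqslant2d$. Represent a holomorphic section of $G$ by $X=f\Phi+Y$ with $Y\in\overline{F_{-1}}$. Then $\bar\partial X=fB$. Also $\partial X=(\partial f)\Phi+(f\bar B+\partial Y)$, where the last term lies in $\overline{F_{-1}}$. From $\|\partial X\|=\|\bar\partial X\|$ we get
$$
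Q(f)=-\|f\bar B+\partial Y\|^2.
$$
Hence $\ind\Phi\geqslant2d-\dim Z$, where $Z\subset H^0(G)$ consists of the sections with $\partial X\in F_0$. It remains to show that $\dim Z\leqslant d$ when $d\geqslant3$.

The projection $Z\to H^0(L_r)$ is injective. Indeed, if $X\not\equiv0$ and the least $j$ with $X\in F_j$ is smaller than $r$, then $\partial X\notin F_j$. The image has no base points, since $Z$ contains the classes of constant vectors.

Let $R$ be the zero divisor of $\partial\colon L_{r-1}\to L_r$. Its degree is $\rho=\deg L_r-\deg L_{r-1}$. The line $F_{r-1}^\perp\subset F_{-1}$, taken for the bilinear product, is dual to $L_r$. By duality it has local holomorphic generators $v$ such that $\partial v$ vanishes on $R$. For $X\in Z$ we have $\partial(X\cdot v)=X\cdot\partial v$, which also vanishes on $R$.

Let $M_R$ be the singular curve with normalization $M$ whose local functions are those with differential vanishing on $R$. It has arithmetic genus $1+\rho$. We have shown that $Z$ is a space of sections of a line bundle $L$ on $M_R$ of degree $\deg L_r$.

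If $h^1(L)=0$, then $\dim Z\leqslant\deg L_r-\rho=\deg L_{r-1}\leqslant d$. Otherwise Clifford's theorem gives $\dim Z\leqslant\frac12\deg L_r+1\leqslant d+1$. Suppose that $\dim Z=d+1$. Then $\deg L_r=2d=\rho$, so $L$ is neither trivial nor dualizing. Hence there is a map $M\to\mathbb P^1$ of degree two whose differential vanishes on $R$. Such a map has four simple branch points, so $2d\leqslant4$.
\end{proof}

\subsection{Proof of Theorems~\ref{main2} and~\ref{main3}.}
Let $k=\ind\Phi\geqslant1$. If $\Phi$ is isotropic, then Proposition~\ref{isoprop} gives $\cE(\Phi)\leqslant\max(16\pi,8\pi k)\leqslant16\pi\lceil k/2\rceil$.

Let $\Phi$ be non-isotropic. Theorem~\ref{main1} gives $k\geqslant\nu-\delta=2m-1$, that is, $m\leqslant\lceil k/2\rceil$. Let $\mu$ be one half of the push-forward of $U\,dx\,dy$ under the conformal double covering $M\to M/\{\pm1\}=\Sp^2$. By Proposition~\ref{pos}, the inequality $\int|du|^2\geqslant\int|u|^2d\mu$ holds on a subspace of codimension at most $m$ in $C^\infty(\Sp^2)$.

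The density of $\mu$ is non-negative, integrable and smooth away from four points. Approximate it from below by a smooth non-negative density, and add a small positive constant. This gives smooth metrics on $\Sp^2$ with $\lambda_m\geqslant1-o(1)$ and area $\mu(\Sp^2)+o(1)$. Theorem~\ref{sphere} yields $\mu(\Sp^2)\leqslant8\pi m$. By Proposition~\ref{pot},
$$
\cE(\Phi)=\int_MU=2\mu(\Sp^2)\leqslant16\pi m\leqslant16\pi\lceil k/2\rceil.
$$
This proves Theorem~\ref{main2}.

Now fix a conformal class on the torus and write $\Lambda_k=\Lambda_k(\T,[g])$, so that $\Lambda_0=0$. By Theorems~\ref{exist} and~\ref{main2}, for every $k\geqslant1$ either $\Lambda_k=\Lambda_{k-1}+8\pi$ or $\Lambda_k\leqslant16\pi\lceil k/2\rceil$. Induction gives $\Lambda_k\leqslant8\pi(k+1)$.

Petrides~\cite{Pet1} proved that $\Lambda_1>8\pi$ in every conformal class on a surface of positive genus. By~(\ref{bubble}) it follows that $\Lambda_k>8\pi k$ for all $k\geqslant1$. If $k$ is even, Theorem~\ref{main2} shows that no harmonic map of index at most $k$ has $\cE(\Phi)=\Lambda_k$. By Theorem~\ref{exist}, equality holds in~(\ref{bubble}), and $\Lambda_k$ is not attained by a smooth metric. This proves Theorem~\ref{main3}. \qed

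\end{document}
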